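\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cMb}{\overline{\mathcal{M}}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\jet}{\operatorname{jet}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\title{Divisors on $\Mb_{g,n}$ and short geodesics}
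\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the asymptotic cohomology of divisors on $\Mb_{g,n}$, in every degree and every genus, by the average Betti numbers of the complex of short geodesics on a hyperbolic surface. This is an analogue of Demazure's formula for toric varieties. As a consequence we obtain hyperbolic criteria for ampleness and bigness, and we show that effective divisors force the existence of surfaces without short geodesics.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the moduli space $\Mb_{g,n}$, going back to Mumford \cite{Mum77}, is to decide which divisors are ample and which are effective. Much of the work on it has been guided by toric varieties, where both cones can be read off from the boundary. This analogy led to Fulton's conjectures and to the question of Hu and Keel \cite{HK00} whether $\Mb_{0,n}$ is a Mori dream space. It also motivated the construction of many birational models and flips through geometric invariant theory by Giansiracusa, Jensen and Moon \cite{GJM13}. Its literal forms are now known to be false. The space $\Mb_{0,n}$ is not a Mori dream space for $n\ge 7$ \cite{CT15,Bra26}, and for large $n$ its effective cone is not polyhedral \cite{CLTU23} and the F-conjecture fails \cite{Ale26}.

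In this paper we show that the toric formula for cohomology nevertheless survives, in every genus, as a system of inequalities. On a toric variety the cohomology of a divisor is a sum over characters. Each character contributes the reduced cohomology of a simplicial complex, formed by the boundary divisors along which it does not vanish to the required order (see \cite{HKP06}). On $\Mb_{g,n}$ we replace characters by hyperbolic surfaces, and orders of vanishing by the numbers $\ell^2/4\pi^2$, where $\ell$ is the length of a simple closed geodesic.

\subsection{The setup}

We work over $\CC$ and assume $N:=3g-3+n\ge1$. Let $\delta_j$ be the classes of the irreducible boundary divisors of the stack $\cMb_{g,n}$, let $\delta$ be their sum, and let $\kappa=12\lambda-\delta+\sum\psi_i$ be the usual ample class. We consider the $\QQ$-divisors
\[
D=\kappa-\sum_j t_j\delta_j,\qquad t_j\in\QQ_{\ge0}.
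\]
On $\Mb_{0,n}$ every class is a positive multiple of such a divisor. On $\Mb_g$ the positive multiples are the classes $a\lambda-\sum b_i\delta_i$ with $12b_i\ge a>0$.

We view a point $X\in M_{g,n}$ as a complete hyperbolic surface with $n$ cusps. Pinching a simple closed geodesic $\gamma\subset X$ leads to one of the boundary divisors $\delta_j$, and we set $t(\gamma)=t_j$. We call $\gamma$ \textbf{short} if
\[
\ell(\gamma)<2\pi\sqrt{t(\gamma)}.
\]
Let $\Sigma_t(X)$ be the finite simplicial complex whose simplices are the sets of pairwise disjoint short geodesics, and put
\[
\beta_q(X)=\dim\widetilde H^{q-1}(\Sigma_t(X),\CC).
\]
Thus $\beta_0(X)$ is $1$ if $X$ has no short geodesic and $0$ otherwise. We write $\PP$ and $\EE$ for probability and expectation with respect to the Weil--Petersson measure, scaled to have mass one. Recall the asymptotic cohomology $\widehat h^q(D)=\limsup_k N!\,h^q(kD)/k^N$ of \cite{Kur06}, so that $\widehat h^0=\vol$.

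\begin{theorem}\label{thm:main}
For every $q\ge0$, as $k\to\infty$ through sufficiently divisible integers,
\[
\sum_{i=0}^q(-1)^{q-i}h^i(\Mb_{g,n},kD)\;\le\;\frac{k^N}{N!}\,\vol(\kappa)\;\EE\Big[\sum_{i=0}^q(-1)^{q-i}\beta_i\Big]+o(k^N),
\]
with equality for $q=N$. In particular,
\[
\widehat h^q(D)\le\vol(\kappa)\,\EE[\beta_q].
\]
\end{theorem}

There is no positivity assumption on $D$, and the lengths $2\pi\sqrt{t_j}$ may be arbitrarily large. The theorem therefore applies far from the nef cone, where short geodesics cross one another.

\subsection{Volumes and the effective cone}

The cases $q=0,1$ bound the volume on both sides. Let $|\pi_0(\Sigma_t)|$ be the number of connected components of $\Sigma_t$.

\begin{corollary}\label{cor:vol}
We have
\[
1-\EE\,|\pi_0(\Sigma_t)|\;\le\;\frac{\vol(D)}{\vol(\kappa)}\;\le\;\PP(X\text{ has no short geodesic}).
\]
In particular, $D$ is big if $\Sigma_t(X)$ has fewer than one component on average. Both inequalities are equalities if $\Sigma_t(X)$ is almost always empty or connected.
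\end{corollary}

\begin{corollary}\label{cor:eff}
Suppose that $D$ is pseudo-effective. For $0<\theta<1$, the probability that $\ell(\gamma)\ge2\pi\sqrt{\theta\,t(\gamma)}$ for all simple closed geodesics $\gamma$ is at least $(1-\theta)^N$. If every $t_j$ is positive, then there is a hyperbolic surface on which
\[
\ell(\gamma)\ge2\pi\sqrt{t(\gamma)}\quad\text{for every simple closed geodesic }\gamma.
\]
\end{corollary}

For example, let $s(\Mb_g)$ be the infimum of the $s$ for which $s\lambda-\delta$ is effective, and let $\sys_g$ be the largest systole of a closed hyperbolic surface of genus $g$. Then for every $g\ge2$,
\begin{equation}\label{eq:slope}
s(\Mb_g)\;\ge\;\frac{12}{1+\sys_g^2/4\pi^2}.
\end{equation}

\subsection{The ample cone}

The higher cohomology detects ampleness.

\begin{corollary}\label{cor:ample}
Suppose that for some $\epsilon>0$ and all rational $\theta\in[1,1+\epsilon)$, the complex $\Sigma_{\theta t}(X)$ is almost always empty or $\CC$-acyclic. Then $D$ is ample.
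\end{corollary}

These results bound the two cones but do not determine them, and the inequalities can be strict (\S\ref{ssec:torus}). The $\psi$-classes enter only through $\kappa$.

\subsection{Previous work}

The form of Theorem \ref{thm:main}, and the localization in Lemma \ref{lem:local}, come from Demailly's holomorphic Morse inequalities \cite{Dem85}. The asymptotic version of the toric formula is due to Hering, K\"uronya and Payne \cite{HKP06}. Mirzakhani used squared lengths as moment maps for the twist flows \cite{Mir07a,Mir07b}. The case $q=N$ of our theorem, which computes $D^N$, already follows from her formulas. The new content is the control of the individual cohomology groups.

The two sides of Corollary \ref{cor:vol} have classical counterparts for Siegel modular forms. These are Tai's count of Fourier--Jacobi coefficients \cite{Tai82}, and the bounds on orders of vanishing that come from reduction theory (see \cite{PY00}). Lower bounds of order $1/g$ for $s(\Mb_g)$ can be found in \cite{Pan12}. Bakker and Grushevsky study its asymptotics in \cite{BG26}, and we claim no improvement on their asymptotic results.

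Our main local computation uses the Liouville action, which is a potential for the Weil--Petersson metric by work of Zograf and Takhtajan \cite{ZT87}. The polydiscs on which we evaluate it are complex earthquakes in the sense of McMullen \cite{McM98}. The idea that powers of a plumbing parameter correspond to squared geodesic lengths is familiar in conformal field theory \cite{Ver90}.

\subsection{Outline}
\begin{itemize}
\item[\S2:] We fix a smooth cover of $\Mb_{g,n}$ and recall the hyperbolic metric on $\kappa$.
\item[\S3:] We compute the connection on $\kappa$ along a torus of twists (Prop \ref{prop:twist}).
\item[\S4:] We express the cohomology of $kD$ through a complex of jets along the boundary (Prop \ref{prop:jets}). We show that sections with zero jets are small where geodesics are short (Prop \ref{prop:small}).
\item[\S5:] We bound the ranks of the differentials in this complex from below (Prop \ref{prop:rank}) and deduce the results above.
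\item[\S6:] We give examples in genus zero, in low genus and in large genus.
\end{itemize}

\section{Preliminaries}

For standard facts on $\cMb_{g,n}$, including the ampleness of $\kappa$, the nefness of the $\psi$-classes and the normal bundles of the strata, we refer to \cite{ACG11}.

\subsection{A smooth cover}

By \cite{Loo94,BP00} there is a smooth projective variety $\Yb$ with a finite surjective morphism to $\cMb_{g,n}$ that is \'etale over $\cM_{g,n}$. For $g=0$ one may take $\Yb=\Mb_{0,n}$. Let $Y\subset\Yb$ be the preimage of $\cM_{g,n}$, and let $K$ be the canonical bundle of $\Yb$. We identify a point of $Y$ with the surface $X$ lying over it.

A point $p\in\Yb$ has a polydisc neighborhood $U$ with one coordinate $z_\gamma$ for each node $\gamma$ of the corresponding curve. The boundary is $\prod z_\gamma=0$, and the smoothing parameter $\tau_\gamma$ of the node is a unit times $z_\gamma^{m_\gamma}$ for some $m_\gamma\ge1$. Each node determines a vanishing cycle, and hence a simple closed geodesic, on every surface of $U\cap Y$. We denote this geodesic by $\gamma$ as well.

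\subsection{Multicurves}

Let $Y_q$ be the space of tuples $(X;\gamma_1,\ldots,\gamma_q)$, where $X\in Y$ and the $\gamma_i$ are pairwise disjoint simple closed geodesics on $X$. This is a covering space of $Y=Y_0$, in general of infinite degree. A point of $Y_q$ is \textbf{short} if each $\gamma_i$ is short.

Let $C^q(X)$ be the space of alternating functions on the short points of $Y_q$ over $X$, with differential
\begin{equation}\label{eq:cob}
(\dd F)(X;\gamma_0,\ldots,\gamma_q)=\sum_{i=0}^q(-1)^iF(X;\gamma_0,\ldots,\widehat{\gamma_i},\ldots,\gamma_q).
\end{equation}
The cohomology of this complex in degree $q$ has dimension $\beta_q(X)$. Write $c_q(X)=\dim C^q(X)$, and let $r_q(X)$ be the rank of $\dd$ on $C^q(X)$. Then
\begin{equation}\label{eq:euler}
\sum_{i=0}^q(-1)^{q-i}\beta_i=\sum_{i=0}^q(-1)^{q-i}c_i-r_q.
\end{equation}

We normalize the Weil--Petersson form as
\[
\omega=\frac{1}{2\pi^2}\sum_i d\ell_i\wedge d(\text{twist}_i),
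\]
so that it represents $\kappa$, and we put $\mu=\omega^N/N!$. For a stable graph $G$, let $\cMb_G$ be the product of the moduli stacks attached to its vertices. For an edge $e$, let $\psi_e',\psi_e''$ be the cotangent classes at its two branches, and let $t_e$ be the coefficient of its boundary divisor. Mirzakhani's integration formula \cite{Mir07a} and her formula for volumes \cite{Mir07b} give
\begin{equation}\label{eq:mirz}
\int_{\cM_{g,n}}c_q\,d\mu=\sum_G\frac1{|\mathrm{Aut}\,G|}\int_{0<s_e<t_e}\Big(\int_{\cMb_G}\exp\big(\kappa+\sum_e s_e(\psi_e'+\psi_e'')\big)\Big)\prod_e ds_e.
\end{equation}
Here $G$ runs over the stable graphs with $q$ edges, and integrals are taken over the stacks. We have substituted $s_e=\ell_e^2/4\pi^2$ in her formulas, so that $\ell_e\,d\ell_e=2\pi^2ds_e$. In particular, $c_q$, $r_q$ and $\beta_q$ are integrable.

\subsection{The hyperbolic metric on $\kappa$}

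For a family $f:\mathcal C\to B$ of stable pointed curves, put $\Omega=\omega_{\mathcal C/B}(p_1+\cdots+p_n)$. The Deligne pairing $L=\langle\Omega,\Omega\rangle$ is a line bundle on $B$ of class $\kappa$, compatible with base change. A smooth metric $\rho_0$ on $\Omega$ induces a continuous metric $\|\cdot\|_{\rho_0}$ on $L$. Over the locus of smooth fibers this metric is smooth, with Chern form $f_*(c_1(\rho_0)^2)$ \cite{Del87,Mor99}.

We identify a metric on $\Omega$ with the dual conformal metric on the punctured fiber. Thus $c_1(e^{2u}\rho_0)=c_1(\rho_0)+\frac1{2\pi}\Delta u\,dA$. A smooth conformal metric on a punctured smooth fiber is \textbf{cusped} if near each puncture it equals $|dz|^2/(|z|\log|z|)^2$ in some local coordinate. Deligne's construction extends to a cusped metric $\rho=e^{2u}\rho_0$ through the usual change of metric formula
\begin{equation}\label{eq:anomaly}
\log\|\cdot\|_\rho=\log\|\cdot\|_{\rho_0}-\int_X u\,\big(c_1(\rho_0)+c_1(\rho)\big).
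\end{equation}
We write $\|\cdot\|$ for the metric obtained from the hyperbolic metrics of the fibers. By work of Wolpert and Freixas i Montplet \cite{Wol90,Wol07,Fre09}, it is smooth on $\cM_{g,n}$, its Chern form there is $\omega$, and it extends to a continuous metric on $L$ over $\cMb_{g,n}$. Let $\nabla$ be its Chern connection.

We need the classical variational property of the hyperbolic metric.

\begin{lemma}\label{lem:min}
Let $\mathbf e$ be a nonzero vector in the fiber of $L$ at a smooth pointed curve $X$. Among cusped metrics on $X$, the hyperbolic metric minimizes
\[
\mathcal S(\rho)=\log\|\mathbf e\|_\rho+\frac1{2\pi}\mathrm{Area}(\rho).
\]
\end{lemma}

\begin{proof}
Let $\rho=e^{2u}\rho_0$ be hyperbolic and let $\rho'=e^{2v}\rho$ be cusped. On a horocycle of length $\epsilon$ we have $u=O(\log\frac1\epsilon)$, while $v$ and the hyperbolic gradients of $u$ and $v$ are bounded. We may therefore integrate by parts without boundary terms. Since $c_1(\rho)=dA/2\pi$, formula \eqref{eq:anomaly} gives
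\[
\log\|\mathbf e\|_{\rho'}-\log\|\mathbf e\|_\rho=-\int_X v\,\big(c_1(\rho)+c_1(\rho')\big)=\frac1{2\pi}\int_X\big(|dv|^2-2v\big)\,dA.
\]
Hence
\[
\mathcal S(\rho')-\mathcal S(\rho)=\frac1{2\pi}\int_X\big(|dv|^2+e^{2v}-1-2v\big)\,dA\ge0.\qedhere
\]
\end{proof}

\section{Twisting and plumbing}

In this section we show that a torus of Fenchel--Nielsen twists is the distinguished boundary of a holomorphic polydisc, along which $\nabla$ has the same form as in the toric case. The geodesics may have any length.

\subsection{The plumbing family}

Fix a hyperbolic surface $X$ and disjoint simple closed geodesics $\gamma_1,\ldots,\gamma_r$. Let $\ell_i$ be their lengths, and put
\[
s_i=\ell_i^2/4\pi^2.
\]
For small $a>0$ they have disjoint closed collars with coordinates $w\in\CC/2\pi\sqrt{-1}\,\mathbb Z$, where $\xi=\operatorname{Re}w$ lies in $[-a,a]$. On the $i$th collar the metric is $e^{2\phi_i(\xi)}|dw|^2$, with $e^{\phi_i(\xi)}=\sqrt{s_i}\,\sec(\sqrt{s_i}\,\xi)$. Note that
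\begin{equation}\label{eq:ode}
\phi_i''=e^{2\phi_i},\qquad e^{2\phi_i}-(\phi_i')^2=s_i.
\end{equation}

For $|\tau_i|<e^a$, remove the part $|\xi|\le a/2$ of the $i$th collar and insert the neck
\[
\{(x,y)\;|\;xy=\tau_i,\ |x|<e^a,\ |y|<e^a\}.
\]
We glue by $x=e^w$ where $a/2<\xi<a$ and by $y=e^{-w}$ where $-a<\xi<-a/2$. This gives a holomorphic family of stable pointed curves $X_\tau$ over the polydisc $P=\{|\tau_i|<e^a\}$, which is a product outside the necks. On the torus $T=\{|\tau_i|=1\}$, the surface $X_\tau$ is obtained from $X$ by twisting along each $\gamma_i$ through the angle $\arg\tau_i$.

\subsection{The connection along the torus}

\begin{proposition}\label{prop:twist}
There is a nowhere vanishing holomorphic section $\mathbf e$ of $L$ over $P$ such that, at every point of $T$,
\[
\|\mathbf e\|=1\qquad\text{and}\qquad\nabla\mathbf e=-\sum_{i=1}^r s_i\,\frac{d\tau_i}{\tau_i}\otimes\mathbf e.
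\]
\end{proposition}

\begin{proof}
Choose a smooth metric on $\Omega|_X$ for which $dw$ has norm one on the collars. Declaring $dx/x=-dy/y$ to have norm one on the necks, we obtain a smooth metric $\rho_0$ on $\Omega$ over the whole family. Its Chern form vanishes on the necks and is pulled back from $X$ elsewhere, so $c_1(\rho_0)^2=0$. The local weights of $\|\cdot\|_{\rho_0}$ are therefore continuous on $P$ and pluriharmonic away from $\prod\tau_i=0$. It follows that they are pluriharmonic on $P$. Hence there is a holomorphic section $\mathbf e$ with $\|\mathbf e\|_{\rho_0}=1$ everywhere.

For $\tau$ near $T$ we now define a cusped metric $\rho_\tau$ on $X_\tau$. Outside the necks it is the hyperbolic metric of $X$. Put $\eta_i=-\log|\tau_i|$. On the $i$th neck the function $\xi=-\log|y|$ ranges over $(-a,a+\eta_i)$, and $\log|x|=\xi-\eta_i$. Fix a smooth function $\chi$ that is $0$ for $\xi\le-a/4$ and $1$ for $\xi\ge a/4$, and on this neck set
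\[
\rho_\tau=e^{2u}\rho_0,\qquad u(\xi)=\phi_i\big(\xi-\eta_i\chi(\xi)\big).
\]
This agrees with the metric of $X$ near both ends of the neck. For $\tau\in T$ it is the hyperbolic metric of $X_\tau$.

We compute $\mathcal S(\rho_\tau)$ from \eqref{eq:anomaly}. The complement of the necks contributes a constant. The $i$th neck contributes
\[
\int_{-a}^{a+\eta_i}\big(-uu''+e^{2u}\big)\,d\xi=\int_{-a}^{a+\eta_i}\big((u')^2+e^{2u}\big)\,d\xi+\text{constant},
\]
which is a smooth function of $\eta_i$ alone. At $\eta_i=0$ the variation of $u$ is $\dot u=-\chi\phi_i'$. By \eqref{eq:ode}, the derivative of this contribution at $\eta_i=0$ is
\[
\big((\phi_i')^2+e^{2\phi_i}\big)(a)+\big[2\phi_i'\dot u\big]_{-a}^{a}+2\int_{-a}^a\big(e^{2\phi_i}-\phi_i''\big)\dot u\,d\xi=\big(e^{2\phi_i}-(\phi_i')^2\big)(a)=s_i.
\]
Thus $\mathcal S(\rho_\tau)=\text{constant}+\sum s_i\eta_i+O(|\eta|^2)$.

The hyperbolic area is $2\pi(2g-2+n)$. By Lemma \ref{lem:min}, the smooth function
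\[
\mathcal S(\rho_\tau)-\log\|\mathbf e(\tau)\|-(2g-2+n)
\]
is nonnegative near $T$. It vanishes on $T$, so its differential vanishes there too. Consequently $\|\mathbf e\|$ is constant on $T$, and we rescale $\mathbf e$ to make this constant one. Moreover,
\[
d\log\|\mathbf e\|^2=-\sum_i s_i\,d\log|\tau_i|^2
\]
at each point of $T$. The result follows because $\nabla\mathbf e=\partial\log\|\mathbf e\|^2\otimes\mathbf e$.
\end{proof}

\section{Jets along the boundary}

From now on $k$ is a positive integer with $kt_j\in\mathbb Z$ for all $j$.

\subsection{The complex of jets}

Let $Z_q$ be the space of points of $\Yb$ together with an ordered $q$-tuple of distinct nodes $(\gamma_1,\ldots,\gamma_q)$. It is smooth and projective of dimension $N-q$, and it is locally identified with $\{z_{\gamma_1}=\cdots=z_{\gamma_q}=0\}$. Let $E_q$ be its thickening defined locally by the ideal
\begin{equation}\label{eq:ideal}
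\big(\tau_{\gamma_1}^{kt(\gamma_1)},\ldots,\tau_{\gamma_q}^{kt(\gamma_q)}\big).
\end{equation}
Components on which some $t(\gamma_i)$ is zero are discarded. The space $E_q$ is finite over $\Yb=E_0$, and the symmetric group $S_q$ acts freely on it. Let $J_k^q$ be the alternating part of $H^0(E_q,K\otimes L^k)$. Formula \eqref{eq:cob} makes $J_k^\bullet$ into a complex.

\begin{proposition}\label{prop:jets}
The complex $J_k^\bullet$ computes $H^\bullet(\Yb,K+kD)$, and
\[
\dim J_k^q=k^N\int_Y c_q\,d\mu+O(k^{N-1}).
\]
\end{proposition}

\begin{proof}
Let $\mathcal J^q$ be the alternating part of the push-forward of $\OO_{E_q}$ to $\Yb$. Locally, $\mathcal J^\bullet$ is the tensor product of the complexes $\OO\to\OO/(\tau_\gamma^{kt(\gamma)})$, one for each node. Up to units these equations are powers of distinct coordinates, so $\mathcal J^\bullet$ is a resolution of $\OO(-k\sum t_j\delta_j)$.

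On a component $Z$ of $Z_q$, let $M_i$ be the conormal bundle of the branch $z_{\gamma_i}=0$. The class of $M_i$ is $(\psi_i'+\psi_i'')/m_{\gamma_i}$, which is nef. The sheaf $K\otimes L^k$ on $E_q$ has a filtration whose quotients over $Z$ are
\[
(K\otimes L^k)|_Z\otimes\bigotimes_i M_i^{a_i}=K_Z\otimes L^k\otimes\bigotimes_i M_i^{a_i+1},\qquad 0\le a_i<k\,m_{\gamma_i}t(\gamma_i).
\]
They have no higher cohomology, by Kodaira vanishing. The same then holds for $\mathcal J^q\otimes K\otimes L^k$, which proves the first assertion.

Since $S_q$ acts freely, $\dim J_k^q$ is $1/q!$ times the sum of the Euler characteristics of these quotients. Apply Riemann--Roch and write $a_i=km_{\gamma_i}s_i$. Up to an error $O(k^{N-1})$, we obtain
\[
\frac{k^N}{q!}\sum_Z\Big(\prod_i m_{\gamma_i}\Big)\int_{0<s_i<t(\gamma_i)}\Big(\int_Z\exp\big(\kappa+\sum_i s_i(\psi_i'+\psi_i'')\big)\Big)\prod_i ds_i.
\]
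The stack of stable curves with an unordered set of $q$ nodes is $\coprod_G[\cMb_G/\mathrm{Aut}\,G]$. When each $Z$ is counted with multiplicity $\prod m_{\gamma_i}$, the space $Z_q$ has degree $q!\deg(\Yb/\cMb_{g,n})$ over it. The second assertion now follows from \eqref{eq:mirz}.
\end{proof}

\subsection{Holomorphic cochains}

We will represent jets by sections on the covering spaces $Y_q$.

\begin{definition}
A \textbf{regular $q$-cochain} is an alternating holomorphic section $F$ of $K\otimes L^k$ on $Y_q$ with the following property. For every $p\in\Yb$ and all distinct nodes $\gamma_1,\ldots,\gamma_q$ of the curve at $p$, the section $X\mapsto F(X;\gamma_1,\ldots,\gamma_q)$ extends holomorphically to a neighborhood of $p$.
\end{definition}

Reducing these extensions modulo \eqref{eq:ideal} gives an element $\jet(F)\in J^q_k$. If $F$ is regular then so is $\dd F$, defined by \eqref{eq:cob}, and $\jet(\dd F)=\dd\jet(F)$.

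For a section $F$ of $K\otimes L^k$, the pointwise norm $|F|^2$ is a volume density. We write $\|F\|_V^2=\int_V|F|^2$.

\begin{lemma}\label{lem:regular}
An alternating holomorphic section $F$ on $Y_q$ with $\|F\|_{Y_q}<\infty$ is regular.
\end{lemma}

\begin{proof}
The map $X\mapsto(X;\gamma_1,\ldots,\gamma_q)$ is an open embedding of $U\cap Y$ into $Y_q$, and the metric on $L$ is continuous on $U$. So $F$ gives a locally square integrable holomorphic $N$-form on the complement of a divisor in $U$. Such a form extends.
\end{proof}

\subsection{Cochains with zero jet}

The next result is the link between vanishing along the boundary and hyperbolic length.

\begin{proposition}\label{prop:small}
Let $r\ge1$, and let $V\subset Y_r$ be a compact set of short points. There are a compact set $V'\subset Y_r$ and a constant $C$ such that, for all large $k$, every regular $r$-cochain $F$ with $\jet(F)=0$ satisfies
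\[
\|F\|_V^2\le\frac Ck\,\|F\|_{V'}^2.
\]
\end{proposition}

\begin{proof}
Choose $k_0$ so that $L^{k_0}\otimes K^{-1}$ is generated by finitely many global sections on $\Yb$. It suffices to prove the corresponding estimate, with respect to $\mu$, for the product $G$ of $F$ with each of them. Thus $G$ is a section of $L^{k'}$, where $k'=k+k_0$, whose extensions lie in the ideals \eqref{eq:ideal}.

Put $m=(\deg Y/\cM_{g,n})!$. Given $(X;\gamma_1,\ldots,\gamma_r)\in Y_r$, substitute $\tau_i=\zeta_i^m$ in the plumbing family. The cover $Y\to\cM_{g,n}$ becomes trivial where all $\zeta_i\ne0$. We obtain a holomorphic map
\[
\Phi:\{0<|\zeta_i|<e^{a/m}\}\to Y_r
\]
that sends $(1,\ldots,1)$ to the given point. The restrictions of these maps to $\{|\zeta_i|=1\}$ are the orbits of a smooth action of a compact torus on $Y_r$, by twisting. This action preserves the lengths $\ell(\gamma_i)$, and it preserves $\mu$ by the formula for $\omega$. We may therefore enlarge $V$ and assume that it is invariant. By compactness, there is an $\epsilon>0$ such that $s_i\le t(\gamma_i)-2\epsilon$ on $V$.

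Fix a point of $V$ and write $\Phi^*G=h(\zeta)\,\mathbf e^{k'}$, with $\mathbf e$ as in Proposition \ref{prop:twist}. The function $h$ has a Laurent expansion $\sum h_\alpha\zeta^\alpha$ on the whole domain of $\Phi$. Since $\Yb\to\cMb_{g,n}$ is finite, the composition of $\Phi$ with the map to $\Yb$ extends over the polydisc. Near the origin the $\gamma_i$ are the vanishing cycles, with smoothing parameters $\zeta_i^m$. Hence $h$ is holomorphic at the origin and lies in the ideal generated by the $\zeta_i^{mkt(\gamma_i)}$. In other words,
\[
h_\alpha\neq0\quad\Longrightarrow\quad\alpha_i/m\ge k\,t(\gamma_i)\ \text{ for some }i.
\]

Let $\nabla_i$ be the covariant derivative with respect to the angle $\arg\tau_i$. Proposition \ref{prop:twist} shows that on the orbit we have $\|\mathbf e\|=1$ and
\[
\nabla_i\big(\zeta^\alpha\mathbf e^{k'}\big)=\sqrt{-1}\,\big(\alpha_i/m-k's_i\big)\,\zeta^\alpha\mathbf e^{k'}.
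\]
For large $k$ we have $kt(\gamma_i)-k's_i\ge\epsilon k$ throughout $V$. By Parseval's identity,
\[
\sum_i\int|\nabla_iG|^2\ge\epsilon^2k^2\int|G|^2
\]
on every orbit in $V$. The twist vector fields are bounded on $V$, so integrating over $V$ gives
\[
\int_V|G|^2\,d\mu\le\frac{C_1}{k^2}\int_V|\nabla G|^2\,d\mu.
\]

On the other hand, $G$ is holomorphic and $L^{k'}$ has Chern form $k'\omega$. Thus
\[
\tfrac{\sqrt{-1}}{2\pi}\,\partial\bar\partial|G|^2=\tfrac{\sqrt{-1}}{2\pi}\,\langle\nabla G,\nabla G\rangle-k'|G|^2\omega.
\]
Multiply by $\omega^{N-1}$ and by a fixed nonnegative cutoff function that equals $1$ on $V$ and has compact support $V'$. Integration by parts gives
\[
\int_V|\nabla G|^2\,d\mu\le C_2\,k\int_{V'}|G|^2\,d\mu.
\]
Combining the two estimates proves the proposition.
\end{proof}

\section{From geodesics to cohomology}

In this section we show that the differentials of $J_k^\bullet$ have at least the ranks predicted by the complexes $C^\bullet(X)$.

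\subsection{Localized sections}

The following is a simple case of the spectral estimates in \cite{Dem85}.

\begin{lemma}\label{lem:local}
Let $B\subset Y$ be a relatively compact coordinate ball, and let $\epsilon>0$. For large $k$ there are spaces $Q_k$ of smooth sections of $K\otimes L^k$ with compact support in $B$ such that
\[
\dim Q_k\ge(1-\epsilon)k^N\mu(B),\qquad\|\bar\partial f\|^2_B\le o(k)\,\|f\|_B^2\quad\text{uniformly for }f\in Q_k.
\]
\end{lemma}

\begin{proof}
Around each point of $\overline B$ choose coordinates $z$ and a holomorphic frame of $L$ whose squared norm is $\exp(-\pi|z|^2+O(|z|^3))$, with uniform constants. Fix a small $\eta>0$. We can fill all but a fraction $\eta$ of $B$ with disjoint balls $\{|z|<R\}$ of this kind, where $c\,k^{-2/5}\le R\le k^{-2/5}$ and $c>0$ is independent of $k$. To do so, take a maximal packing at one scale and repeat a bounded number of times at smaller scales.

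Since $kR^3\to0$, the norm on such a ball agrees with the Gaussian norm of weight $e^{-\pi k|z|^2}$ up to a factor $1+o(1)$. Consider the polynomials of degree at most $(1-2\eta)\pi kR^2$. They form a space of dimension
\[
(1+o(1))\,(1-2\eta)^Nk^N\mu(\{|z|<R\}).
\]
Monomials are orthogonal on every sphere, and the mass of a monomial of degree $j$ gives $\pi k|z|^2$ a gamma distribution with mean and variance $j+N$. Since $kR^2\to\infty$, all but a fraction $o(1)$ of the mass of each of our polynomials lies in $\{|z|^2\le(1-\eta)R^2\}$.

Multiply the polynomials by a cutoff function $\chi$ that equals $1$ on this smaller ball and is supported in $\{|z|<R\}$. We can arrange that $|\bar\partial\chi|^2=O(R^{-2})=o(k)$. Now take $Q_k$ to be the sum of the resulting spaces over all the balls, with $\eta$ sufficiently small.
\end{proof}

\subsection{Ranks of the differentials}

\begin{proposition}\label{prop:rank}
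For every $q\ge0$,
\[
\rank\big(\dd:J_k^q\to J_k^{q+1}\big)\ge k^N\int_Y r_q\,d\mu-o(k^N).
\]
\end{proposition}

\begin{proof}
The surfaces having a simple closed geodesic of length exactly $2\pi\sqrt{t(\gamma)}$ form a closed set of measure zero. On its complement $\Sigma_t(X)$ is locally constant. Given $\epsilon>0$, choose finitely many coordinate balls $B_b$ with disjoint compact closures in this complement such that
\[
\sum_b r_q(B_b)\,\mu(B_b)\ge\int_Y r_q\,d\mu-\epsilon.
\]
Over $B_b$ the complexes $C^\bullet(X)$ are identified with a single complex $C^\bullet_b$. Let $R_b\subset C_b^q$ be a complement to the kernel of $\dd$, and let $Q_{b,k}$ be given by Lemma \ref{lem:local}. Set
\[
W_k=\bigoplus_b Q_{b,k}\otimes R_b.
\]
We regard $w\in W_k$ as a smooth, alternating, compactly supported section of $K\otimes L^k$ on $Y_q$, extended by zero outside the short sheets over the $B_b$. Then
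\[
\dim W_k\ge(1-\epsilon)k^N\Big(\int_Y r_q\,d\mu-\epsilon\Big),\qquad\|\bar\partial w\|^2_{Y_q}\le o(k)\,\|w\|^2_{Y_q}.
\]
Let $V\subset Y_{q+1}$ be the compact set of short points over $\bigcup\overline{B_b}$. Since $\dd$ is injective on each $R_b$, there is a $c>0$, independent of $k$, with
\begin{equation}\label{eq:lower}
\|\dd w\|_V\ge c\,\|w\|_{Y_q}.
\end{equation}

Let $\Pi w$ be the orthogonal projection of $w$ onto the square integrable holomorphic sections on $Y_q$. It is alternating, and it is regular by Lemma \ref{lem:regular}. The manifold $Y_q$ carries a complete K\"ahler metric, because it covers a quasi-projective manifold. The $L^2$ estimate for $(N,1)$-forms \cite[Th\'eor\`eme 4.1]{Dem82} therefore applies to the K\"ahler form $\omega$ and the bundle $L^k$, whose Chern form is $k\omega$. It gives
\begin{equation}\label{eq:proj}
\|w-\Pi w\|^2_{Y_q}\le\frac{C}{k}\,\|\bar\partial w\|^2_{Y_q}\le o(1)\,\|w\|^2_{Y_q}.
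\end{equation}

For any compact set $V'\subset Y_{q+1}$, the operator $\dd$ is bounded from $L^2(Y_q)$ to $L^2(V')$, independently of $k$. Indeed, the maps $Y_{q+1}\to Y_q$ are local isomorphisms whose fibers meet $V'$ in a bounded number of points. Hence \eqref{eq:lower} and \eqref{eq:proj} show that, for large $k$,
\[
\|\dd\Pi w\|_V\ge\tfrac c2\,\|w\|_{Y_q}.
\]
Suppose now that $\dd\jet(\Pi w)=0$. Then $\dd\Pi w$ is a regular cochain with zero jet, and Proposition \ref{prop:small} gives
\[
\|\dd\Pi w\|_V^2\le\frac Ck\,\|\dd\Pi w\|^2_{V'}\le\frac{C'}k\,\|w\|^2_{Y_q}.
\]
For large $k$ this forces $w=0$. Thus $w\mapsto\dd\jet(\Pi w)$ is injective on $W_k$, and the rank is at least $\dim W_k$. Since $\epsilon$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:jets},
\[
\sum_{i=0}^q(-1)^{q-i}h^i(\Yb,K+kD)=\sum_{i=0}^q(-1)^{q-i}\dim J_k^i-\rank\big(\dd|_{J_k^q}\big).
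\]
By Propositions \ref{prop:jets} and \ref{prop:rank} and by \eqref{eq:euler}, this is at most
\[
k^N\int_Y\sum_{i=0}^q(-1)^{q-i}\beta_i\,d\mu+o(k^N).
\]
For $q=N$ the rank and $r_N$ both vanish, so equality holds.

Let $p:\Yb\to\Mb_{g,n}$ be the map to the coarse space. Then $\mu(Y)=\deg(p)\vol(\kappa)/N!$. For a sufficiently ample divisor $A$, the sheaf $\OO(-A)^{\oplus\deg p}$ embeds in both $p_*K$ and $\OO^{\oplus\deg p}$, with cokernels supported in dimension less than $N$. The twists of these cokernels by $kD$ have cohomology of dimension $O(k^{N-1})$ \cite[Example 1.2.33]{Laz04}. Therefore
\[
h^i(\Yb,K+kD)=\deg(p)\,h^i(\Mb_{g,n},kD)+O(k^{N-1}),
\]
and the inequalities follow. Adding those for $q$ and $q-1$ gives the bound on $\widehat h^q(D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
The upper bound is the case $q=0$. The lower bound follows from the case $q=1$, since $h^1\ge0$ and $\beta_0-\beta_1=1-|\pi_0(\Sigma_t)|$. The two bounds agree when $\beta_1=0$ almost everywhere.
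\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eff}]
For rational $\theta$, the divisor $\kappa-\theta\sum t_j\delta_j=(1-\theta)\kappa+\theta D$ has volume at least $(1-\theta)^N\vol(\kappa)$. Corollary \ref{cor:vol} gives the first claim, and real $\theta$ are handled by approximation from above. If all $t_j>0$, the loci in question are nonempty, nested and compact, by Mumford's compactness theorem. Any point in their intersection is the required surface.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ample}]
For small rational $\eta\ge0$, the class $D-\eta\kappa$ is a positive multiple of $\kappa-(1-\eta)^{-1}\sum t_j\delta_j$. By Theorem \ref{thm:main}, $\widehat h^q(D-\eta\kappa)=0$ for all $q>0$, and by continuity \cite{Kur06} the same holds for small real $\eta\ge 0$. Since $\kappa$ is ample, this vanishing implies that $D$ is ample, by the theorem of de Fernex, K\"uronya and Lazarsfeld \cite{dFKL07}.
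\end{proof}

\section{Examples}

\subsection{The punctured torus}\label{ssec:torus}

On $\Mb_{1,1}$ we have $\delta=12\kappa$, so $D=(1-12t)\kappa$. Any two simple closed geodesics meet, so $\Sigma_t(X)$ is a finite set, and by \eqref{eq:mirz} its average size is $12t$. The lower bound in Corollary \ref{cor:vol} is thus an equality whenever $D$ is effective.

By the collar lemma \cite{Bus92}, two geodesics shorter than $2\operatorname{arcsinh}1$ cannot meet. Corollary \ref{cor:ample} therefore shows that $D$ is ample for $t<0.0787$. The largest systole is $2\operatorname{arccosh}\frac32$, so Corollary \ref{cor:eff} shows that $D$ is not effective for $t>0.0939$. The true threshold is $\frac1{12}=0.0833\ldots$. In particular, the upper bound in Corollary \ref{cor:vol} is strict at $t=\frac1{12}$.

\subsection{Genus zero}

Even the zero divisor gives a nontrivial statement about hyperbolic spheres.

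\begin{corollary}
Let $n\ge4$, and let $w_{ij}=w_{ji}$, for $i\ne j$, be rational numbers with $\sum_{j\ne i}w_{ij}=1$ for all $i$. Suppose that $w(I):=\sum_{i\in I,\,j\notin I}w_{ij}$ exceeds $1$ whenever $2\le|I|\le n-2$. Then there is a hyperbolic sphere with $n$ cusps on which, for every $I$, each simple closed geodesic separating $I$ from $I^c$ has length at least $2\pi\sqrt{w(I)-1}$.
\end{corollary}

\begin{proof}
On $\Mb_{0,n}$ the class $\psi_i+\psi_j$ is the sum of the boundary divisors that separate $i$ from $j$. Hence $\sum\psi_i=\sum w(I)\delta_I$, and so $\kappa-\sum(w(I)-1)\delta_I=0$. Now apply Corollary \ref{cor:eff}.
\end{proof}

With equal weights we obtain a single sphere on which, for every $i$, the geodesics enclosing $i$ cusps have length at least $2\pi\sqrt{(i-1)(n-i-1)/(n-1)}$.

\subsection{Slopes}

For $0<s<12$, the class $s\lambda-\delta$ on $\Mb_g$ is a positive multiple of $\kappa-(\frac{12}s-1)\delta$. If it is effective, Corollary \ref{cor:eff} gives $\sys_g^2\ge4\pi^2(\frac{12}s-1)$, which proves \eqref{eq:slope}. In genus two, $\sys_2=2\operatorname{arccosh}(1+\sqrt2)$ and the bound is $9.70\ldots$, while $s(\Mb_2)=10$. In general the area bound $\sys_g\le2\log(4g-2)$ \cite{Bus92} gives
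\[
s(\Mb_g)\ge\frac{12\pi^2}{\pi^2+\log^2(4g-2)}\qquad\text{for all }g\ge2.
\]

\subsection{Large genus}

Finally, the volume bounds are asymptotically sharp arbitrarily far from the nef cone. Fix a rational $t>0$ and let $D=\kappa-t\delta$ on $\Mb_g$. Mirzakhani and Petri \cite[\S4]{MP19} show that, as $g\to\infty$, the number of short geodesics converges in law to a Poisson variable with mean
\[
\Lambda(t)=\int_0^{2\pi\sqrt t}\frac{\cosh x-1}{x}\,dx.
\]
They also show that the expected number of intersecting pairs of short geodesics tends to zero. Geodesics in different components of $\Sigma_t(X)$ intersect, so $\EE[\beta_1]\to0$. The two sides of Corollary \ref{cor:vol} differ by $\EE[\beta_1]$, and hence both converge to $e^{-\Lambda(t)}$. In particular, $\kappa-t\delta$ is big for large $g$, so that $s(\Mb_g)\to0$; compare \cite{BG26}.

\begin{thebibliography}{CLTU23}

\bibitem[ACG11]{ACG11} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of algebraic curves II}, Springer, 2011.

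\bibitem[Ale26]{Ale26} V. Alexeev, \emph{The F-conjecture is false}, arXiv:2612.44920.

\bibitem[BG26]{BG26} B. Bakker and S. Grushevsky, \emph{The asymptotic slopes of $\bar M_g$ and $\bar A_g$}, arXiv:2612.02343.

\bibitem[BP00]{BP00} M. Boggi and M. Pikaart, \emph{Galois covers of moduli of curves}, Compositio Math. 120 (2000).

\bibitem[Bra26]{Bra26} L. Braun, \emph{The moduli space of stable rational curves with seven marked points is not a Mori Dream Space}, arXiv:2611.41144.

\bibitem[Bus92]{Bus92} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CLTU23]{CLTU23} A.-M. Castravet, A. Laface, J. Tevelev and L. Ugaglia, \emph{Blown-up toric surfaces with non-polyhedral effective cone}, J. Reine Angew. Math. 800 (2023).

\bibitem[CT15]{CT15} A.-M. Castravet and J. Tevelev, \emph{$\Mb_{0,n}$ is not a Mori dream space}, Duke Math. J. 164 (2015).

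\bibitem[Del87]{Del87} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem[Dem82]{Dem82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982).

\bibitem[Dem85]{Dem85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985).

\bibitem[dFKL07]{dFKL07} T. de Fernex, A. K\"uronya and R. Lazarsfeld, \emph{Higher cohomology of divisors on a projective variety}, Math. Ann. 337 (2007).

\bibitem[Fre09]{Fre09} G. Freixas i Montplet, \emph{An arithmetic Riemann--Roch theorem for pointed stable curves}, Ann. Sci. \'Ec. Norm. Sup. 42 (2009).

\bibitem[GJM13]{GJM13} N. Giansiracusa, D. Jensen and H.-B. Moon, \emph{GIT compactifications of $M_{0,n}$ and flips}, Adv. Math. 248 (2013).

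\bibitem[HK00]{HK00} Y. Hu and S. Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem[HKP06]{HKP06} M. Hering, A. K\"uronya and S. Payne, \emph{Asymptotic cohomological functions of toric divisors}, Adv. Math. 207 (2006).

\bibitem[K\"ur06]{Kur06} A. K\"uronya, \emph{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. 128 (2006).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Loo94]{Loo94} E. Looijenga, \emph{Smooth Deligne--Mumford compactifications by means of Prym level structures}, J. Algebraic Geom. 3 (1994).

\bibitem[McM98]{McM98} C. McMullen, \emph{Complex earthquakes and Teichm\"uller theory}, J. Amer. Math. Soc. 11 (1998).

\bibitem[Mir07a]{Mir07a} M. Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).

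\bibitem[Mir07b]{Mir07b} M. Mirzakhani, \emph{Weil--Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. 20 (2007).

\bibitem[Mor99]{Mor99} A. Moriwaki, \emph{The continuity of Deligne's pairing}, Internat. Math. Res. Notices (1999).

\bibitem[MP19]{MP19} M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem[Mum77]{Mum77} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem[Pan12]{Pan12} R. Pandharipande, \emph{Descendent bounds for effective divisors on $\Mb_g$}, J. Algebraic Geom. 21 (2012).

\bibitem[PY00]{PY00} C. Poor and D. Yuen, \emph{Linear dependence among Siegel modular forms}, Math. Ann. 318 (2000).

\bibitem[Tai82]{Tai82} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. 68 (1982).

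\bibitem[Ver90]{Ver90} H. Verlinde, \emph{Conformal field theory, two-dimensional quantum gravity and quantization of Teichm\"uller space}, Nuclear Phys. B 337 (1990).

\bibitem[Wol90]{Wol90} S. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. 31 (1990).

\bibitem[Wol07]{Wol07} S. Wolpert, \emph{Cusps and the family hyperbolic metric}, Duke Math. J. 138 (2007).

\bibitem[ZT87]{ZT87} P. Zograf and L. Takhtajan, \emph{On Liouville's equation, accessory parameters, and the geometry of Teichm\"uller space for Riemann surfaces of genus $0$}, Mat. Sb. 132 (1987).

\end{thebibliography}

\end{document}
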